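\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\newcommand{\ee}{{\mathrm e}}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\dd}{{\mathrm d}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Dense eigenvalue crossings in driven crystals]{Dense eigenvalue crossings and absolutely continuous spectrum in driven crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

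\begin{abstract}
Floquet band theory and its topological indices are formulated for finitely many bands. A Schr\"odinger operator that is periodic in space and time has infinitely many, and their crossings are dense. We determine what remains of the band picture, for smooth potentials of any size in any dimension. For almost every quasi-momentum the Floquet--Bloch waves are complete. For almost every driving frequency the quasi-energy spectrum is the whole circle and is purely absolutely continuous, and every state moves ballistically. This extends Thomas' theorem to driven crystals. It holds for every frequency in dimension one, and also in dimension two when the potential has finitely many spatial harmonics. In contrast, for a generic potential the quasi-momenta that carry a Floquet--Bloch wave form a meagre set, so that there is no eigenvector bundle to which a topological index could be attached. The proof of absolute continuity continues the bands to complex frequencies, where the equation is parabolic.
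\end{abstract}

\maketitle

\section{Introduction}

Periodic driving can give a crystal topological properties that it lacks at rest \cite{OA,RLBL}. In a lattice model the propagator is a family of $N\times N$ unitary matrices, and its topology can be read from the points where two eigenvalues cross. This was proposed by Nathan and Rudner \cite{NR} and proved by Gomi and Tauber \cite{GT}. The theory needs the eigenvalues after one period to form separated continuous bands. With disorder, a mobility gap can take the place of this separation \cite{ST}.

The systems behind these models, such as irradiated graphene \cite{OA}, helical waveguide arrays \cite{Re} and shaken optical lattices \cite{Jo}, obey a Schr\"odinger equation on $\R^d$ with a potential periodic in space and time. There $N$ is infinite. An unbounded spectrum is wrapped around the circle of quasi-energies, and already without potential each band crosses others on a dense set of quasi-momenta. Three questions then come before any index. Do Floquet--Bloch waves exist, and are they complete? Do the bands disperse, so that the spectrum is absolutely continuous? Are they continuous, so that they define vector bundles?

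For a static crystal the first and third questions are settled by the compactness of the resolvent, and the second is Thomas' theorem \cite{Th}. The general theory of periodic equations \cite{Ku1,Ku2} rests on a Fredholm property that the time-dependent Schr\"odinger equation does not have. At fixed quasi-momentum, absolutely continuous spectrum can be excluded when the level spacings grow \cite{Ho2}, and KAM methods give point spectrum for small driving and most frequencies \cite{DS,EK}. These results do not determine the spectral type of the crystal. Work on continuous Floquet media has therefore turned to effective gaps and metastable edge states \cite{SW,HSW}, and to invariants of truncated models \cite{BM}. Hone, Ketzmerick and Kohn \cite{HKK} argued on physical grounds that dense avoided crossings make Floquet states nowhere continuous in their parameters. To our knowledge, the three questions have remained open.

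We first show that for every smooth potential and every frequency, the Floquet--Bloch waves are complete for almost every quasi-momentum. Our main result is that, in every dimension and for almost every frequency, the spectrum is purely absolutely continuous and transport is ballistic. The driving need not be weak or fast. We then remove the exceptional frequencies in dimension one, and in dimension two for potentials with finitely many spatial harmonics. Finally we answer the third question in the negative: for a generic potential, bands exist only on a meagre set of quasi-momenta. Thus Floquet band theory survives in the continuum as a measurable theory, but not as a topological one.

Completeness is obtained from Bourgain's separation of resonant sites \cite{Bo}, extended to all lattices in \cite{BeM}, and from the elimination of double resonances used in localization theory \cite{vDK}. The main step is to continue an eigenvalue, which is embedded in dense point spectrum, from a Cantor set of real frequencies into the upper half-plane. Boundary uniqueness shows that a flat band stays flat there. A variant of Thomas' estimate excludes flat bands far from the real axis, and Hartogs' lemma then excludes them everywhere. Boundary uniqueness in a complex frequency has been used for KAM curves in \cite{CMS}. The last result is a category argument in the spirit of \cite{CG,Si}.

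Section~\ref{sec:main} contains the statements and an example, and Section~\ref{sec:proofs} the proofs. The separation lemma is proved in Appendix~\ref{app}.

\section{Floquet--Bloch bands of a driven crystal}\label{sec:main}

Let $d\geq1$, let $\Gamma\subset\R^d$ be a lattice, and let $\Gamma^*=\{n\in\R^d\,|\,n\cdot\Gamma\subset2\pi\Z\}$. Let $\cV$ be the Fr\'echet space of smooth real functions $V(x,\theta)$ on $\R^d/\Gamma\times\R/2\pi\Z$. For $V\in\cV$ and $\omega>0$ we consider
\begin{equation}\label{schr}
\ii\partial_t\psi=-\Delta\psi+V(x,\omega t)\psi
\end{equation}
on $L^2(\R^d)$, and denote by $U$ the propagator over one period $T=2\pi/\omega$. The Bloch transform writes $U$ as a direct integral, over a cell of $\Gamma^*$, of unitary operators $U(k)$ on $L^2(\R^d/\Gamma)$. They are obtained by replacing $-\Delta$ with $(-\ii\nabla+k)^2$. The eigenvectors of $U(k)$ are the initial data of the Floquet--Bloch waves.

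For $V=0$ the eigenvalues of $U(k)$ are $\ee^{-\ii T|n+k|^2}$ with $n\in\Gamma^*$. The $n$th one meets another whenever $|n+k|^2-|n'+k|^2\in\omega\Z$ for some $n'\neq n$. This happens on a dense union of hyperplanes, and a potential can couple the two states at each of these crossings.

\subsection{Main theorem}

The bands nevertheless exist almost everywhere.

\begin{thm}\label{thm:pp}
Let $V\in\cV$ and $\omega>0$. For almost every $k\in\R^d$, the operator $U(k)$ has an orthonormal basis of smooth eigenfunctions, and its eigenvalues have finite multiplicity.
\end{thm}

We say that the motion is \emph{ballistic} if, for every unit vector $\psi\in L^2(\R^d)$, the law of $x/(NT)$ under $|U^N\psi(x)|^2\dd x$ converges weakly as $N\to\infty$ to a probability measure on $\R^d$ that has no mass at $0$.

\begin{thm}\label{thm:main}
Let $V\in\cV$. For almost every $\omega>0$, the spectrum of $U$ is the whole unit circle, it is purely absolutely continuous, and the motion is ballistic.
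\end{thm}

The first assertion, that $U$ has no spectral gap, holds for every $\omega$.

\subsection{A version for every frequency}

We say that $V$ has \emph{finitely many spatial harmonics} if $V(x,\theta)=\sum_{m\in\Gamma^*,\,|m|\leq m_0}V_m(\theta)\ee^{\ii m\cdot x}$ for some $m_0>0$.

\begin{thm}\label{thm:every}
Let $V\in\cV$. Suppose that $d=1$, or that $d=2$ and $V$ has finitely many spatial harmonics. Then the conclusions of Theorem~\ref{thm:main} hold for every $\omega>0$.
\end{thm}

In the remaining cases we do not know whether exceptional frequencies can occur.

\begin{exmp}
A static crystal $V_0$ in a uniform oscillating electric field has the Hamiltonian $(-\ii\nabla+\mathcal A(\omega t))^2+V_0(x)$, where $\mathcal A$ is smooth, $2\pi$-periodic and of mean zero. Let $r$ be periodic with $\omega r'=2\mathcal A$. Translation by $r(\omega t)$ and multiplication by a time-dependent phase turn the equation into \eqref{schr} with $V(x,\theta)=V_0(x+r(\theta))$.

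Take $d=2$ and $V_0(x)=g\sum_{i=1}^3\cos(b_i\cdot x)$, where the $b_i$ have equal length and sum to zero, and let the polarization be circular. This is a continuum model of the driven honeycomb lattice of \cite{OA,Jo}. Theorem~\ref{thm:every} applies to it for every depth $g$, every field strength and every frequency.
\end{exmp}

\subsection{Absence of continuous bands}

The null set in Theorem~\ref{thm:pp} cannot be removed. In the sense of category it is typically almost everything.

\begin{thm}\label{thm:generic}
Let $\omega>0$. For every $V$ in a dense $G_\delta$ subset of $\cV$, the set of $k\in\R^d$ for which $U(k)$ has an eigenvalue is meagre.
\end{thm}

\begin{rem}
For such $V$, every nonempty open set contains a $k$ for which $U(k)$ has no nonzero invariant subspace of finite dimension. So there is no Floquet--Bloch bundle of finite rank, even locally, and the band Chern numbers of \cite{GT} have no exact counterpart. The relative evolution that defines the winding number needs a spectral gap \cite{RLBL} or a mobility gap \cite{ST}, and neither exists when Theorem~\ref{thm:main} or~\ref{thm:every} applies. These indices can still describe \eqref{schr} over long finite times, as in \cite{SW,HSW}.
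\end{rem}

\section{Proofs}\label{sec:proofs}

\subsection{The quasi-energy operator}

Subtracting from $V$ its spatial mean multiplies $U$ by a phase. From now on $V$ belongs to the subspace $\cV_0$ of potentials whose spatial mean vanishes for all $\theta$. Let
\[
K(\omega,k)=-\ii\omega\partial_\theta+(-\ii\nabla+k)^2+V .
\]
In the basis $\ee^{\ii(j\theta+n\cdot x)}$, indexed by the sites $y=(j,n)$ of $\Lambda=\Z\times\Gamma^*$, this is the operator $D+V$ on $\ell^2(\Lambda)$ with domain $\{u\in\ell^2\,|\,Du\in\ell^2\}$. Here $V$ acts by convolution with a rapidly decreasing sequence $\hat V$, and $D$ is diagonal with entries
\[
D_y=\omega j+(n+k)\cdot(n+k).
\]
This makes sense for complex $\omega$ and $k$. For real parameters $K$ is self-adjoint, and $\ee^{-\ii TK(\omega,k)}$ is unitarily equivalent to $1\otimes U(k)$ \cite{Ho1,Ya}. The same holds for the direct integrals over $k$. The map $u\mapsto u(\cdot,0)$ identifies $\ker(K-E)$ with $\ker(U(k)-\ee^{-\ii TE})$.

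We write $\langle y\rangle=1+|y|$, and $h^s$ for the space with norm $\|u\|_s=\|\langle y\rangle^su\|_{\ell^2}$. For finite $X\subset\Lambda$, $K_X$ is the compression of $K$ to $\ell^2(X)$. Put $M=2\|\hat V\|_{\ell^1}+1$. Given $E\in\C$, a site $y$ is \emph{singular} if $|D_y-E|\leq M$. If $X$ has no singular site, then $\|(K_X-E)^{-1}\|\leq2$.

\begin{lem}\label{lem:decay}
Let $(\omega,k)$ range over a compact subset of $\{\re\omega>0\}\times\C^d$. For every $N$ there is $C_N$ such that, for all finite $X$ and all $E$ for which $G=(K_X-E)^{-1}$ exists,
\[
|G(y,w)|\leq C_N(1+\|G\|)^2\langle y-w\rangle^{-N}.
\]
\end{lem}

\begin{proof}
Let $S\subset X$ be the set of singular sites, and let $G_0=(K_{X\setminus S}-E)^{-1}$, extended by zero. The Neumann series bounds $|G_0(y,w)|$ by $\sum_{\ell\geq0}M^{-\ell-1}|\hat V|^{*\ell}(y-w)$. This is the sequence of Fourier coefficients of a smooth function, so it decreases rapidly. The Schur complement $F=1_S(K-E-VG_0V)1_S$ satisfies
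\begin{equation}\label{schur}
G=G_0+(1-G_0V)1_SF^{-1}1_S(1-VG_0),\qquad F^{-1}=1_SG1_S .
\end{equation}
It is therefore enough to prove the estimate for $F^{-1}$.

Join two points of $S$ when their distance is at most $B\geq2$. Along such a step, $|n+\re k|^2$ changes by at most $B\re\omega+2M$. Project a path to $\Gamma^*$ and erase its loops. By Lemma~\ref{lem:chain}, at most $B^C$ steps remain. This bounds the change of $n$ and of $|n+\re k|^2$ between the endpoints. Since both endpoints are singular, it also bounds the change of $j$. So the connected components of $S$ have diameter at most $B^{C'}$.

Let $y,w\in S$ be at a large distance $r$, take $B=r^{1/(2C')}$, and let $\chi$ be the indicator function of the component of $y$. Then $\chi(w)=0$. The off-diagonal entries of $F$ decrease rapidly, so $\|[\chi,F]\|\leq C_NB^{-N}$ for every $N$. We conclude from
\[
F^{-1}(y,w)=[\chi,F^{-1}](y,w)=-\big(F^{-1}[\chi,F]F^{-1}\big)(y,w).\qedhere
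\]
\end{proof}

Throughout, we set
\[
A=2d+2,\qquad B_y=\{w\in\Lambda\,|\,|w|\leq|y|^{1/4}\},\qquad Q_y=y+B_y .
\]
The next lemma takes the place of elliptic regularity.

\begin{lem}\label{lem:reg}
Let $(\omega,k,E)$ range over a set of parameters, with $(\omega,k)$ as in Lemma~\ref{lem:decay}. Suppose that on this set
\begin{equation}\label{cubes}
\|(K_{Q_y}-E)^{-1}\|\leq C|y|^{A+2}\qquad\text{for all }|y|\geq R_0 .
\end{equation}
Let $\sigma=A+d+3$ and $s,s'\geq0$. Then every polynomially bounded $u$ satisfies, uniformly in the parameters,
\begin{equation}\label{apriori}
\|u\|_s\leq C_{s,s'}\big(\|(K-E)u\|_{s+\sigma}+\|u\|_{-s'}\big).
\end{equation}
\end{lem}

\begin{proof}
Let $f=(K-E)u$. For large $|y|$ put $Q=Q_y$ and $G=(K_Q-E)^{-1}$. Then
\begin{equation}\label{poisson}
u(y)=(G1_Qf)(y)-\sum_{w\notin Q}(G1_QV)(y,w)\,u(w).
\end{equation}
The first term is at most $C|y|^{-s-d-1}\|f\|_{s+\sigma}$. By Lemma~\ref{lem:decay}, the kernel in the second is at most $C_N|y|^{2A+4}\langle y-w\rangle^{-N}$. For $w\notin Q$, both $|y|$ and $|w|$ are at most $2|y-w|^4$. So this kernel is $O(\langle y\rangle^{-N}\langle w\rangle^{-N})$ for every $N$. The finitely many remaining values $u(y)$ are bounded by $C\|u\|_{-s'}$.
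\end{proof}

\subsection{Proof of Theorem~\ref{thm:pp}}

\begin{defn}
A real pair $(\omega,k)$ with $\omega>0$ is \emph{good} if
\[
\dist(\spec K_{B_y},\spec K_{Q_y})>2|y|^{-A}
\]
for all but finitely many of the sites $y=(j,n)$ with $|n|\geq|y|^{1/3}$.
\end{defn}

Good pairs form a Borel set. Theorem~\ref{thm:pp} follows from the next statement.

\begin{prop}\label{prop:good}
For every $\omega>0$, the pair $(\omega,k)$ is good for almost every $k$. At a good pair, $K$ has pure point spectrum. Each eigenvalue $E$ has finite multiplicity and rapidly decreasing eigenvectors, and satisfies
\begin{equation}\label{realcubes}
\|(K_{Q_y}-E)^{-1}\|\leq|y|^A\qquad\text{for all large }|y| .
\end{equation}
\end{prop}

\begin{proof}
Let $k$ range over a fixed ball, and let $y=(j,n)$ be large with $|n|\geq|y|^{1/3}$. In the direction $n/|n|$, the $k$-derivative of $K_{Q_y}$ is at least $|y|^{1/3}$, while that of $K_{B_y}$ has norm at most $3|y|^{1/4}$. By the min-max principle, the difference between an ordered eigenvalue of $K_{Q_y}$ and one of $K_{B_y}$ increases at rate at least $1$. There are $O(|y|^{(d+1)/2})$ such differences. So the separation fails on a set of measure $O(|y|^{(d+1)/2-A})$. This is summable over $\Lambda$, and the first claim follows from the Borel--Cantelli lemma.

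Let $(\omega,k)$ be good, let $E$ be real, and let $u\neq0$ be a polynomially bounded solution of $(K-E)u=0$. We claim that $\dist(E,\spec K_{B_y})\leq|y|^{-A}$ for all large $|y|$. Otherwise, apply \eqref{poisson} at a fixed site with $Q=B_y$, along a sequence of $y$ for which the claim fails. By Lemma~\ref{lem:decay} the right side tends to zero, so $u=0$. The claim and goodness give \eqref{realcubes} when $|n|\geq|y|^{1/3}$. For the other large $y$, the set $Q_y$ has no singular site. Lemma~\ref{lem:reg} now shows that $u$ decreases rapidly. It also gives $\|u\|_1\leq C\|u\|_0$ on the eigenspace, which is therefore finite-dimensional.

Finally, let $\mu_{yw}$ be the matrix elements of the spectral measure of $K$, and let $\rho=\sum_y\langle y\rangle^{-d-2}\mu_{yy}$. For $\rho$-almost every $E$, the sequences $y\mapsto(\dd\mu_{yw}/\dd\rho)(E)$ are polynomially bounded solutions, and they do not all vanish. Hence $\rho$ is carried by the eigenvalues.
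\end{proof}

We will use that the eigenvalues and an orthonormal system of eigenvectors of a measurable family of self-adjoint operators can be enumerated measurably \cite{GK}. In particular, the sets of parameters to which we apply Fubini's theorem are measurable.

\subsection{Continuation to complex parameters}

Fix a nonzero vector $a\in\Gamma$. In the two-dimensional case of Theorem~\ref{thm:every}, we choose $a$ so that
\begin{equation}\label{choice}
\text{$a$ is parallel to no $m\in\Gamma^*$ with }0<|m|\leq m_1:=3(A+3)m_0 .
\end{equation}
Let $W$ be the diagonal operator $2a\cdot(n+k)$, which is the derivative of $K$ in the direction $a$. An eigenvalue at a good pair is called \emph{stationary} if its eigenprojection $P$ satisfies $PWP=0$. The aim of this subsection and the next is the following.

\begin{prop}\label{prop:key}
For almost every $\omega$, the set of $k$ such that $(\omega,k)$ is good and has a stationary eigenvalue is null. Under the assumptions of Theorem~\ref{thm:every}, this holds for every $\omega$.
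\end{prop}

We treat two families together, according to the parameter that is made complex:
\begin{itemize}
\item[(F)] $K(z)=K(z,k)$, with $k\in\R^d$ fixed;
\item[(Q)] $K(z)=K(\omega,k_0+za)$, with $\omega>0$ and $k_0\in\R^d$ fixed, under the assumptions of Theorem~\ref{thm:every}.
\end{itemize}
In case (Q), for real $s$ we write $k=k_0+sa$ and $\kappa=\dist(a\cdot k,2\pi\Z)$. We discard the countably many $s$ for which $\kappa=0$.

\begin{lem}\label{lem:fred}
\textup{(a)} For $\im\omega>0$ and $k\in\C^d$, the operators $K(\omega,k)$ form a holomorphic family with a fixed domain, and $K-E$ is Fredholm of index zero for all $E\in\C$.

\textup{(b)} In case \textup{(Q)}, the operators $K(z)$ with $\im z>0$ form a holomorphic family with a fixed domain. Suppose that
\[
|a|^2|\re z-s|\leq\kappa/2,\qquad|\im E|\leq\kappa\im z/2 .
\]
Then $\im(D_y-E)$ has the sign of $a\cdot(n+k)$ and modulus at least $\kappa\im z/2$, and $K(z)-E$ is Fredholm of index zero.
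\end{lem}

\begin{proof}
In (a), $1+|D_y|$ is comparable to $1+|j|+|n|^2$, locally uniformly in the parameters. So the domain is fixed and embeds compactly in $\ell^2$.

In (b), we have $\im D_y=2\im z\,\big(a\cdot(n+k)+|a|^2(\re z-s)\big)$, which gives the lower bound. Also $1+|D_y|$ is comparable to $1+|\omega j+|n+k_0|^2|+|a\cdot n|$, so the domain is fixed. The operator $R=(D-E)^{-1}$ is bounded, and it is compact if $d=1$. If $d=2$, let $(i,m)$ be in the support of $\hat V$, so that $m$ and $a$ are linearly independent. If $D_y$ and $D_{y+(i,m)}$ both stay bounded, then so do $a\cdot n$ and $m\cdot n$, and hence $y$. It follows that $RVR$ is compact. In both cases $(VR)^2$ is compact, so $1+VR$ is Fredholm of index zero.
\end{proof}

For real $s$ we consider the truncated cone
\[
\mathcal C_\epsilon(s)=\{z\in\C\,|\,|\re z-s|<\im z<\epsilon\}.
\]

\begin{lem}\label{lem:cone}
In either case, let the real parameter $s$ be good, and let $E_0$ be a stationary eigenvalue of $K(s)$ with eigenprojection $P_0$. There are $C,\epsilon>0$ such that, for $z\in\mathcal C_\epsilon(s)$, the operator $K(z)$ has a Riesz projection $P(z)$ with
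\[
\|P(z)-P_0\|_{h^0\to h^2}\leq C|z-s| .
\]
\end{lem}

\begin{proof}
Write $\delta=|z-s|$ and $J=P_0K'(s)P_0$. In case (F) let $b=\|J\|+1$. In case (Q) we have $J=0$, and we let $b=\kappa/4$. Consider the region
\begin{equation}\label{wedge}
z\in\mathcal C_\epsilon(s),\qquad|E-E_0|\leq b\delta .
\end{equation}
For small $\epsilon$, Lemma~\ref{lem:fred} applies there.

\emph{Step 1: the bound \eqref{cubes} holds uniformly on \eqref{wedge}.} Let $|y|$ be large. The operator $K_{Q_y}(z)-E$ differs from $K_{Q_y}(s)-E_0$ by $O(|y|\delta)$. So \eqref{realcubes} gives the bound when $\delta\leq|y|^{-A-2}$. For larger $\delta$ we show that the inverse is $O(1/\delta)$. We may assume that $Q_y$ contains a singular site. Taking the real part of $D$ at that site, we find that all $(j,n)\in Q_y$ satisfy
\[
j\leq-c|y|,\qquad|n|\geq c|y|^{1/2}.
\]
Since $V$ is self-adjoint, it is enough that $\im(D-E)$ have constant sign on $Q_y$ and modulus at least $c\delta$. In case (F) this holds because $\im D=j\im z$. In case (Q) it holds by Lemma~\ref{lem:fred}(b), unless $a\cdot(n+k)$ changes sign on $Q_y$. That can only happen if $d=2$.

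In this last situation $|a\cdot n|\leq C|y|^{1/4}$ on $Q_y$. By \eqref{choice} we then have $|m\cdot n|\geq c|y|^{1/2}$ for $m\in\Gamma^*$ with $0<|m|\leq m_1$. Hence the values of $D$ at two sites of $Q_y$ whose $n$-components differ by such an $m$ are at least $c|y|^{1/2}$ apart. We use \eqref{schur} with
\[
S=\{w\in Q_y\,|\,|D_w-E|\leq|y|^{1/3}\},\qquad\|G_0\|\leq2|y|^{-1/3}.
\]
The $n$-components of two sites of $S$ are equal or more than $m_1$ apart. Let $F'$ be the part of $F$ that is block diagonal in $n$. Each factor $V$ changes $n$ by at most $m_0$. So a term in the Neumann series of $F$ that connects different blocks has at least $m_1/m_0$ denominators, and $\|F-F'\|=O(|y|^{-A-3})$. Moreover
\[
\im G_0=-G_0^*\im(D-E)\,G_0=O(|y|^{-2/3+1/4}\delta).
\]
On each block, $\im(D-E)$ is a scalar of modulus at least $c\delta$. Hence each block of $F'$ has definite imaginary part, and $\|F'^{-1}\|\leq C/\delta$. As $\delta\geq|y|^{-A-2}$, a bound of the same form holds for $F^{-1}$, and then for $(K_{Q_y}-E)^{-1}$.

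\emph{Step 2: removing the eigenspace.} Let $L=K(z)-E+P_0$. The range of $P_0$ consists of rapidly decreasing sequences, so \eqref{apriori} also holds with $L$ in place of $K-E$. We claim that, after decreasing $\epsilon$,
\begin{equation}\label{Lbound}
\|u\|_r\leq C_r\|Lu\|_{r+\sigma}\qquad(u\in\ell^2,\ r\geq0).
\end{equation}
By \eqref{apriori} it suffices to treat $r=0$. If this case fails, there are $(z_i,E_i)\to(s,E_0)$ in \eqref{wedge} and $u_i$ with $\|u_i\|_0=1$ and $\|L_iu_i\|_\sigma\to0$. By \eqref{apriori}, $\|u_i\|_{-1}$ is bounded below. So a subsequence converges in $h^{-1}$ to a nonzero $u\in\ell^2$, and $(K(s)-E_0+P_0)u=0$ at every site. Then $u$ lies in the domain of the self-adjoint operator $K(s)-E_0+P_0$, which is injective. This contradiction proves \eqref{Lbound}. The same argument applies to $L^*$. By Lemma~\ref{lem:fred}, $L$ is invertible on \eqref{wedge}.

\emph{Step 3: the Riesz projection.} Let $Y=K(z)-K(s)-(E-E_0)$, so that $LP_0=P_0+YP_0$. By \eqref{Lbound} and its analogue for $L^*$,
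\[
L^{-1}P_0=P_0-L^{-1}YP_0=P_0+O(\delta),\qquad P_0L^{-1}=P_0+O(\delta).
\]
The first error is measured from $h^0$ to $h^2$, and the second on $h^0$. On the range of $P_0$ we obtain
\[
Z:=1-P_0L^{-1}P_0=P_0L^{-1}YP_0=(z-s)J-(E-E_0)+O(\delta^2).
\]
Since $b>\|J\|$, on the circle $|E-E_0|=b\delta$ we have
\[
Z^{-1}=\big((z-s)J-(E-E_0)\big)^{-1}+O(1)=O(1/\delta)
\]
for small $\epsilon$. So this circle lies in the resolvent set of $K(z)$, and there
\[
(K(z)-E)^{-1}=L^{-1}+L^{-1}P_0Z^{-1}P_0L^{-1}.
\]
Integrate against $-\dd E/2\pi\ii$. The first term is holomorphic in the disc and gives $0$. The second gives $P_0+O(\delta)$.
\end{proof}

We now glue the cones. We use the uniqueness theorem of F.~and M.~Riesz and Privalov \cite[Ch.~6]{Po}: on a Jordan domain with rectifiable boundary, a bounded holomorphic function that tends to zero on a boundary set of positive length vanishes identically.

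\begin{lem}\label{lem:priv}
In either case, suppose that the good $s$ with a stationary eigenvalue form a set of positive outer measure. Then there is a domain $\Omega$ in the upper half-plane on which $K(z)$ has a holomorphic family of Riesz projections $P(z)$ of finite nonzero rank, with
\begin{equation}\label{flat}
K(z)P(z)=\lambda(z)P(z),\qquad P(z)WP(z)=0 .
\end{equation}
Here $\lambda$ is holomorphic. Moreover $\Omega$ contains a cone $\mathcal C_\epsilon(s)$ at whose vertex $\lambda$ has a real limit.
\end{lem}

\begin{proof}
For each such $s$ choose a stationary eigenvalue $E_s$, with projection $P_s$. The finite rank projections form a separable set, and outer measure is countably subadditive. So there is a set $\Sigma$ of positive outer measure on which
\begin{itemize}
\item the rank $p$ of $P_s$ and the constants $C,\epsilon$ of Lemma~\ref{lem:cone} are fixed;
\item $|E_s|$ and $\|P_s\|_{h^0\to h^2}$ are bounded, and $\|P_s-P_{s'}\|\leq1/4$.
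\end{itemize}
Decrease $\epsilon$ so that $2C\epsilon\leq1/4$, and then shrink $\Sigma$ to have diameter less than $\epsilon$. The set
\[
\Omega=\bigcup_{s\in\Sigma}\mathcal C_\epsilon(s)=\{z\,|\,\dist(\re z,\Sigma)<\im z<\epsilon\}
\]
is a Jordan domain. Its boundary is rectifiable and contains $\overline\Sigma$.

If $z$ lies in two cones, Lemma~\ref{lem:cone} gives two Riesz projections $P,P'$ of $K(z)$ with $\|P-P'\|\leq3/4$. They commute, so $(P-P')^3=P-P'$, which forces $P=P'$. Thus $P(z)$ is well defined on $\Omega$, and it has rank $p$. It is holomorphic, because locally it can be computed with a fixed contour. Put $\lambda=p^{-1}\tr(KP)$. In the cone at $s$, Lemma~\ref{lem:cone} gives
\[
KP=E_sP_s+O(\im z),\qquad PWP=P_sWP_s+O(\im z)=O(\im z).
\]
Hence $\lambda=E_s+O(\im z)$ there, and the holomorphic functions $(K-\lambda)P$ and $PWP$ are $O(\im z)$ on all of $\Omega$. Their matrix elements vanish by the uniqueness theorem.
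\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}

\subsubsection{Every frequency}

Suppose the second statement fails. By Fubini's theorem, Lemma~\ref{lem:priv} applies to some family (Q). There $W=K'(z)$. Differentiating the first identity in \eqref{flat} and multiplying by $P$ gives $\lambda'P=PWP=0$. So $\lambda$ is a real constant $E$, and $K(z)-E$ is not invertible on a cone $\mathcal C_\epsilon(s)$. By Lemma~\ref{lem:fred}(b) and the analytic Fredholm theorem, it is invertible nowhere on the half-strip $\im z>0$, $|a|^2|\re z-s|<\kappa/2$. But $|D_y-E|\geq\kappa\im z/2$ on this half-strip, so $K(z)-E$ is invertible for large $\im z$. This is a contradiction.

\subsubsection{Almost every frequency}

Suppose the first statement fails. By Fubini's theorem, Lemma~\ref{lem:priv} applies to the family (F) for all $k$ in a set of positive measure, and gives domains $\Omega_k$. Some line $k_0+\R a$ contains uncountably many of these $k$. Among the discs with rational centre and radius, one is contained in $\Omega_k$ for uncountably many $k$ on that line. We call it $\mathcal D$.

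Let $\C_+$ be the upper half-plane and define
\begin{align*}
\mathcal Z&=\{(\omega,\zeta,E)\in\C_+\times\C^2\,|\,K(\omega,k_0+\zeta a)-E\text{ is not invertible}\},\\
\mathcal F&=\{(\omega,E)\in\C_+\times\C\,|\,(\omega,\zeta,E)\in\mathcal Z\text{ for all }\zeta\in\C\}.
\end{align*}
By Lemma~\ref{lem:fred}(a), $\mathcal Z$ is locally the zero set of a holomorphic function. The set $\mathcal F$ of flat bands is an intersection of analytic sets, so it is analytic. It has three properties.

(i) \emph{$\mathcal F$ does not meet $\C_+\times\{E_*\}$, where $E_*=-\|V\|-1$.} Indeed, for real $k$ and $u\neq0$ in the domain,
\[
\im\big\langle u,\omega^{-1}(K-E_*)u\big\rangle=\im(\omega^{-1})\,\big\langle u,(|n+k|^2+V-E_*)u\big\rangle\neq0 .
\]
So $K-E_*$ is injective, and hence invertible.

(ii) \emph{$\mathcal F$ has no point with $\im\omega>2\|V\|$.} For $\zeta=\xi+\ii\eta$ we have
\[
\im(D_y-E)=j\im\omega+2\eta\,a\cdot n+2\eta\,(a\cdot k_0+\xi|a|^2)-\im E .
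\]
Take $\eta=\im\omega/4\pi$. Since $a\cdot n\in2\pi\Z$, the first two terms lie in $(\im\omega)\Z$. Choose $\xi$ so that the last two add up to $\im\omega/2$. Then $|D_y-E|>\|V\|$ uniformly in $y$, and $K-E$ is invertible.

(iii) \emph{$\mathcal F$ has a point above every $\omega\in\mathcal D$.} The slice $\mathcal Z_\omega\subset\C^2$ is an analytic curve, since by the proof of (i) it is not all of $\C^2$. It contains uncountably many points $(\zeta_0,\lambda)$ at which \eqref{flat} holds. At such a point $\lambda$ is an isolated semisimple eigenvalue whose first order perturbation vanishes. So the nearby eigenvalues are $\lambda+o(|\zeta-\zeta_0|)$ \cite[II.2.3 and VII.1.3]{Ka}. A curve has only countably many singular points and irreducible components. Hence one component has uncountably many regular points at which $\dd E=0$. Then $E$ is constant on this component, which is therefore a line $\C\times\{E\}$.

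By (i) and (iii), $\mathcal F$ is an uncountable proper analytic subset of $\C_+\times\C$, so it contains a closed analytic curve. As $\C_+\times\C$ is convex, this curve is the zero set of a holomorphic function $g$. By (i) we can expand
\[
\frac1{g(\omega,E)}=\sum_{\ell\geq0}c_\ell(\omega)(E-E_*)^\ell
\]
near $\C_+\times\{E_*\}$, with $c_\ell$ holomorphic on $\C_+$. The subharmonic functions $\ell^{-1}\log|c_\ell|$ are locally uniformly bounded above. By (ii) they tend to $-\infty$ on the open set $\im\omega>2\|V\|$. By Hartogs' lemma, they tend to $-\infty$ locally uniformly on $\C_+$. So the series defines a holomorphic function on $\C_+\times\C$ whose product with $g$ is $1$. This is impossible, because $g$ has zeros. \qed

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:every}}

Fix $\omega$ for which the conclusion of Proposition~\ref{prop:key} holds. The absence of a gap is proved in Section~\ref{sec:fast}.

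\subsubsection{Velocities}

On a line $k_0+\R a$, consider all pairs $(s,P)$ where $k_0+sa$ is good and $P$ is an eigenprojection of $K$ there. They form a separable metric space, so only countably many are isolated. Let $(s',P')$ tend to $(s,P)$ through other pairs. Then eventually $s'\neq s$, because distinct eigenprojections of one operator are orthogonal. The corresponding eigenvalues satisfy
\[
(E'-E)PP'=(s'-s)\,P\big(W+(s'-s)|a|^2\big)P' .
\]
Dividing by $s'-s$ and passing to the limit shows that $PWP$ is a multiple of $P$. Hence, for almost every $k$, $PWP$ is a multiple of $P$ for every eigenprojection. By Proposition~\ref{prop:key}, for almost every $k$ all these multiples are nonzero.

Let $u_m(k)$, $m\in\mathbb N$, be a measurable orthonormal basis of eigenvectors, with eigenvalues $E_m(k)$. Let $v_m(k)=2\langle u_m,(n+k)u_m\rangle\in\R^d$. We have shown that
\begin{equation}\label{vel}
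a\cdot v_m(k)\neq0\qquad\text{for all $m$ and almost every $k$.}
\end{equation}
Fix $m$. By Lusin's theorem, almost all of $\R^d$ is covered by countably many compact sets $X$ of good points on which $u_m$ is continuous in $\ell^2$ and \eqref{vel} holds. For $k,k+h\in X$,
\[
\big(E_m(k+h)-E_m(k)\big)\langle u_m(k),u_m(k+h)\rangle=\big\langle(2h\cdot(n+k)+|h|^2)u_m(k),u_m(k+h)\big\rangle .
\]
Therefore
\begin{equation}\label{diff}
E_m(k+h)-E_m(k)=h\cdot v_m(k)+o(|h|)\qquad(k,k+h\in X).
\end{equation}

\subsubsection{Absolute continuity}

By \eqref{vel} and \eqref{diff}, the intersection of $X$ with a line parallel to $a$ is a countable union of sets on each of which $|E_m(k)-E_m(k')|\geq c|k-k'|$ for some $c>0$. So if $I\subset\R$ is a Borel null set, then $E_m^{-1}(I)$ is null, by Fubini's theorem. The spectral projection of $K(\omega,k)$ on $I$ thus vanishes for almost every $k$. Hence the direct integral of the $K(\omega,k)$ has purely absolutely continuous spectrum, and so has $U$.

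\subsubsection{Ballistic motion}

For static crystals the following limit law is due to Asch and Knauf \cite{AK}. Write the Bloch transform of $\psi$ as $\sum_mf_m(k)$, where $f_m(k)$ is a multiple of $u_m(k)|_{\theta=0}$ and vanishes unless $E_m(k)\in[0,\omega)$. The $f_m(k)$ are mutually orthogonal. By density, we may assume that the sum is finite and that its support is a compact subset of the interior of the cell. Let $t=NT$, $\xi\in\R^d$ and $h=\xi/t$. Then
\[
\big\langle U^N\psi,\ee^{\ii h\cdot x}U^N\psi\big\rangle=\sum_{m,m'}\int\ee^{\ii t(E_{m'}(k+h)-E_m(k))}\langle f_{m'}(k+h),f_m(k)\rangle\,\dd k .
\]
Translations are continuous in $L^2$, so we may replace $f_{m'}(k+h)$ by $f_{m'}(k)$ as $t\to\infty$. Only the terms $m=m'$ remain. The set of $k\in X$ with $k+h\notin X$ has measure tending to zero. So by \eqref{diff} the phase converges locally in measure to $\ee^{\ii\xi\cdot v_m(k)}$. The limit is
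\[
\sum_m\int\ee^{\ii\xi\cdot v_m(k)}\|f_m(k)\|^2\,\dd k ,
\]
and this formula extends to all $\psi$. It is the characteristic function of a probability measure, which by \eqref{vel} gives no mass to the hyperplane $a^\perp$. \qed

\subsection{Crossings with fast plane waves}\label{sec:fast}

We write $e_y$ for the basis vector at the site $y$.

\begin{lem}\label{lem:fast}
Fix $V\in\cV_0$, $\omega>0$ and a ball in $\R^d$. There is a sequence $n\to\infty$ in $\Gamma^*$ with the following property. For $y=(j,n)$ and $k$ in the ball, there are a finitely supported unit vector $\chi$ and a real number $\mu$, continuous in $k$, such that
\[
\chi=e_y+o(1),\qquad\mu=D_y+o(1),\qquad\|(K-\mu)\chi\|=O(|n|^{-N})
\]
for every $N$, uniformly in $j$ and $k$.
\end{lem}

\begin{proof}
For large $R$, let $\rho=R^{1/(4d)}$. Choose $n$ with $R\leq|n|\leq2R$ and $|m\cdot n|\geq R^{1/2}$ for all $m\in\Gamma^*$ with $0<|m|\leq\rho$. This is possible, since these conditions exclude $O(R^{1/4})$ slabs, each containing $O(R^{d-1/2})$ of the candidates.

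Let $Q$ be the ball of radius $\rho$ around $y$ in $\Lambda$, and let $w=y+(i,m)\in Q$. If $m\neq0$ then $|D_w-D_y|\geq R^{1/2}/2$. If $m=0$ then $D_w-D_y=\omega i$, and $V$ has no matrix element between two such sites. So on the circle $|E-D_y|=\omega/2$, the operator $G_1=(D_Q-E)^{-1}$ is uniformly bounded and $G_1VG_1=O(R^{-1/2})$. The Neumann series gives $(K_Q-E)^{-1}=G_1+O(R^{-1/2})$.

Hence $K_Q$ has one simple eigenvalue $\mu=D_y+o(1)$ inside the circle, with eigenvector $\chi=e_y+o(1)$. Lemma~\ref{lem:decay}, applied on the circle, gives $|\chi(w)|\leq C_N\langle w-y\rangle^{-N}$. Therefore $(K-\mu)\chi=1_{\Lambda\setminus Q}V\chi=O(\rho^{-N})$ for every $N$.
\end{proof}

From now on we choose $j$ so that $|D_y|\leq\omega$ at the centre of the ball. Then $|y|\leq C|n|^2$. Along the diameter parallel to $n$, the number $\mu$ runs from below $-c|n|$ to above $c|n|$. So for any real $E$ and $\epsilon>0$, there are a unit vector $\chi$ and a nonempty open set of $k$ on which $\|(K-E)\chi\|<\epsilon$. Thus the direct integral of the $K(\omega,k)$ has spectrum $\R$, and $U$ has no gap, for every $\omega$.

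\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Since $\cV$ is the product of $\cV_0$ and the space of spatial means, it suffices to work in $\cV_0$. Let $\varphi\in\ell^2(\Lambda)$ be a finitely supported unit vector. Let $\mathcal N_\varphi\subset\cV_0\times\R^d$ be the set of $(V,k)$ for which the spectral measure of $K$ in the state $\varphi$ has an atom of mass at least $3/4$. This atom is unique, and its position satisfies $|E(V,k)|\leq2\|K\varphi\|$.

The finitely supported vectors are a common core, so $K$ is continuous in $(V,k)$ in the strong resolvent sense. The spectral measure is therefore weakly continuous. It follows that $\mathcal N_\varphi$ is closed and that $E(V,k)$ is continuous on it. We show that $\mathcal N_\varphi$ has empty interior.

Suppose that it contains $\mathcal O\times\mathcal B$, where $\mathcal B$ is a ball and $\mathcal O$ is a ball around $V$ in $\cV_0$ for some $C^r$ norm. Apply Lemma~\ref{lem:fast} to $V$ and $\mathcal B$. Regard $\varphi$ as a trigonometric polynomial and put
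\[
V_y=2\gamma\re\big(\varphi\,\ee^{-\ii(j\theta+n\cdot x)}\big),\qquad\gamma=|n|^{-2r-1}.
\]
For large $|n|$ we have $V+V_y\in\mathcal O$. The function $k\mapsto E(V+V_y,k)$ is continuous on $\mathcal B$, and bounded independently of $y$. By the intermediate value theorem it equals $\mu$ at some $k\in\mathcal B$. At this $k$, the operator $K+V_y$ has a unit eigenvector $u$ with eigenvalue $\mu$ and $|\langle u,\varphi\rangle|^2\geq3/4$. Since $\|V_y\|=O(\gamma)$,\[
V_y\chi=V_ye_y+o(\gamma)=\gamma(\varphi+\varphi')+o(\gamma),
\]
where $\varphi'$ is a unit vector supported near $2y$. It is orthogonal to $\varphi$, so $|\langle u,\varphi'\rangle|\leq1/2$. Therefore
\[
0=|\langle u,(K+V_y-\mu)\chi\rangle|\geq\gamma\Big(\frac{\sqrt3-1}2-o(1)\Big)-O(|n|^{-N}),
\]
which is false for $N=2r+2$ and large $|n|$.

Now let $\varphi$ run through a countable set of finitely supported vectors that is dense in the unit sphere. If $K$ has an eigenvector, then $(V,k)$ belongs to one of the sets $\mathcal N_\varphi$. These pairs therefore form a meagre subset of $\cV_0\times\R^d$. By the Kuratowski--Ulam theorem, its section is meagre for all $V$ in a dense $G_\delta$ set.
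\end{proof}

\appendix

\section{Separation of resonant sites}\label{app}

The following lemma is essentially due to Bourgain \cite{Bo}; see \cite{BeM} for general lattices. We include the proof because we need uniformity in $k$.

\begin{lem}\label{lem:chain}
There is a constant $C$, depending only on $\Gamma$, with the following property. Let $k\in\R^d$ and $B\geq2$, and let $n_1,\ldots,n_\ell\in\Gamma^*$ be distinct points with
\[
|n_{i+1}-n_i|\leq B,\qquad\big||n_{i+1}+k|^2-|n_i+k|^2\big|\leq B .
\]
Then $\ell\leq B^C$.
\end{lem}

\begin{proof}
For an interval $I$ of indices, let $\mathcal M(I)$ be the span of the vectors $n_{i'}-n_i$ with $i,i'\in I$. Suppose that $I$ has $L+1\geq2$ elements. For $i,i'\in I$,
\[
2\,|(n_i+k)\cdot(n_{i'}-n_i)|=\big||n_{i'}+k|^2-|n_i+k|^2-|n_{i'}-n_i|^2\big|\leq2(BL)^2 .
\]
Fix $i$ and choose a basis of $\mathcal M(I)$ among the $n_{i'}-n_i$. These are independent lattice vectors, so their Gram determinant is bounded below. Their lengths are at most $BL$. By Cramer's rule, the orthogonal projection of $n_i+k$ on $\mathcal M(I)$ has length at most $(BL)^{C_1}$.

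Let $\ell_r$ be the largest cardinality of an interval $I$ with $\dim\mathcal M(I)\leq r$. Then $\ell_0=1$ and $\ell_d=\ell$. Let $r\geq1$, and let $I$ satisfy $\dim\mathcal M(I)\leq r$ and $|I|>\ell_{r-1}$. Every subinterval $I'$ with $\ell_{r-1}+1$ elements has $\dim\mathcal M(I')\geq r$, so $\mathcal M(I')=\mathcal M(I)$. Hence, for all $i\in I$, the projection of $n_i+k$ on $\mathcal M(I)$ has length at most $(B\ell_{r-1})^{C_1}$. The differences $n_{i'}-n_i$ lie in $\mathcal M(I)$, so they have length at most $2(B\ell_{r-1})^{C_1}$. Since the points are distinct, $\ell_r\leq(B\ell_{r-1})^{C_2}$. The lemma follows by induction on $r$.
\end{proof}

\end{document}
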